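# Determinantal zeros beyond Peres–Virág: Riemann surfaces and Lévy noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peres and Virág proved that the zeros of the Gaussian function of the Hardy space of the disc form the determinantal process with the Bergman kernel. Abreu recently showed that this is essentially the only Gaussian analytic function with determinantal zeros. We show that the Peres–Virág theorem nevertheless holds in every topology, once the monodromy is chosen uniformly at random. On a noncompact Riemann surface, the zeros of the Gaussian function of the Hardy space with a Haar-random character form the Bergman determinantal process, provided only that this function is almost surely not identically zero. By the same mechanism, replacing Gaussian white noise in the Peres–Virág series by variance-gamma noise gives an explicit one-parameter family of power series with determinantal zeros.

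## 1. Introduction

A point process is *determinantal* with kernel $K$ if its correlation functions with respect to area are $\rho_n(z_1,\dots,z_n)=\det[K(z_i,z_j)]$. The *Gaussian function* of a Hilbert space of holomorphic functions is $\sum\xi_ke_k$, where $(e_k)$ is an orthonormal basis and the $\xi_k$ are independent standard complex Gaussians. Its covariance is the reproducing kernel.

### Previous results

Peres and Virág [PV] proved that the zeros of $\sum_{n\ge0}\xi_nz^n$ are determinantal with the Bergman kernel $\pi^{-1}(1-z\bar w)^{-2}$ of the disc $\mathbb D$. They transferred this to simply connected domains by conformal mapping.

Krishnapur [K] obtained weighted Bergman processes on $\mathbb D$ from determinants of Gaussian matrix power series. Fang, Guo, Hou and Zhou [FGHZ] reached non-integer weights, using limits of Blaschke products built from the determinantal points themselves.

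On the annulus $q<|z|<1$, Katori and Shirai [KS] studied $\sum_{n\in\mathbb Z}\xi_nz^n/\sqrt{1+rq^{2n}}$ for fixed $r>0$. They expressed its correlation functions as a permanent times a determinant, with a kernel that depends on all the points.

Abreu [A] proved that a nondegenerate Gaussian analytic function on a plane domain has Hermitian determinantal zeros only if its covariance is $h(z)\overline{h(w)}/(1-\phi(z)\overline{\phi(w)})$, with $h$ zero-free and $\phi$ univalent. So Gaussian functions give only restrictions of the disc process.

### New results

Let $X$ be a connected noncompact Riemann surface with a base point $o$. Its *Bergman process* is the determinantal process whose kernel in local coordinates is
$$K_X(z,w)=\sum_k\varphi_k(z)\overline{\varphi_k(w)}.$$
Here $(\varphi_k\,dz)$ is an orthonormal basis of the holomorphic $1$-forms with $\int|\varphi|^2\,dx\,dy<\infty$.

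Let $\mathbb T$ be the unit circle. The characters $\chi:\pi_1(X)\to\mathbb T$ form a compact group. Let $H^2_\chi(X)$ be the space of holomorphic functions $f$ on the universal cover such that $f\circ\sigma=\chi(\sigma)f$ for all deck transformations $\sigma$, and $|f|^2$ has a harmonic majorant on $X$. The squared norm of $f$ is the value at $o$ of the least such majorant. Let $F_\chi$ be the Gaussian function of $H^2_\chi(X)$. Its zero set is well defined on $X$.

**Theorem A.** *Suppose that $H^2_\chi(X)\ne\{0\}$ for Haar-almost every $\chi$. If $\chi$ is Haar distributed and independent of the Gaussian coefficients, then the zeros of $F_\chi$ form the Bergman process of $X$.*

The hypothesis says only that the zero set is almost surely discrete. It holds for the interior of every compact bordered surface. It also holds for all Parreau–Widom surfaces [W, H], which may have infinite connectivity or genus. In the plane the theorem can be stated with single-valued functions.

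**Corollary.** *Let $\Omega\subset\mathbb C$ be a bounded domain bounded by $g+1$ disjoint analytic curves, and choose one point $a_j$ in each hole. Let $\varrho>0$ be continuous on $\partial\Omega$, and let $U_1,\dots,U_g$ be independent and uniform on $[0,1]$. Give the Hardy space of $\Omega$ the norm*
$$\|f\|^2=\int_{\partial\Omega}|f|^2\prod_j|z-a_j|^{2U_j}\,\varrho\,|dz|.$$
*Then the zeros of its Gaussian function form the Bergman process of $\Omega$. In particular, for $U$ uniform on $[0,1]$, the zeros of*
$$\sum_{n\in\mathbb Z}\frac{\xi_nz^n}{\sqrt{1+q^{2(n+U)}}}$$
*form the Bergman process of the annulus $q<|z|<1$.*

The second theorem deforms the Peres–Virág series on the disc itself. Let $B$ be a complex Brownian motion with $\mathbb E|B_t|^2=t$. Let $\gamma$ be an independent gamma process, so that $\mathbb Ee^{-s\gamma_t}=(1+s)^{-t}$. For $\theta>0$, let $Y_t=B(\gamma_{\theta t})$. This is the complex variance-gamma Lévy process.

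**Theorem B.** *For every $\theta>0$, the zeros in $\mathbb D$ of*
$$F_\theta(z)=\sum_{n\ge0}z^n\int_0^1e^{-2\pi int}\,dY_t$$
*form a determinantal process with kernel*
$$K_\theta(z,w)=\frac1\pi\sum_{k\ge1}\frac{\theta}{\theta+k}\,k\,(z\bar w)^{k-1}.$$

By [HKPV, Theorem 4.5.3], the number of zeros in $|z|<r$ is therefore a sum of independent Bernoulli variables with means $\theta r^{2k}/(\theta+k)$. The Peres–Virág process is the limit $\theta\to\infty$.

These processes lie outside the class found in [A]. The Bergman kernel of an annulus has zeros, whereas the kernels of that class have none. The kernel $K_\theta$ violates Abreu's curvature equation at the origin.

### Method

The proof in [PV] rests on Borchardt's identity, which turns the permanent times the determinant of a Cauchy matrix into one determinant. We show that this identity holds in great generality *up to a total derivative with respect to the weight that defines the norm* (Section 2). The computation is a transgression, as in Chern–Weil theory. Averaging over a translation-invariant family of weights removes the derivative. In Theorem A the invariance comes from Haar measure. In Theorem B it comes from the quasi-invariance of the gamma process.

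We use the following standard facts [PV, Proposition 8; HKPV, Chapters 2–4]. A Gaussian analytic function with covariance $S$ and $S(z,z)>0$ has simple zeros almost surely. At points where the covariance matrix of the values is nonsingular,
$$\pi^n\rho_n=\frac{\operatorname{per}\operatorname{Cov}\big((F'(z_i))_i\mid F(z_1)=\dots=F(z_n)=0\big)}{\det[S(z_i,z_j)]},\qquad \pi\rho_1=\partial\bar\partial\log S(z,z).\tag{1}$$
The correlation functions of a mixture are the averages of the correlation functions. A determinantal process with a Hermitian kernel is determined by its correlation functions. Inner products are linear in the first variable.

## 2. Borchardt's identity up to a total derivative

Let $\mu$ be a finite measure on a compact metric space $\Gamma$, and let $H\subset L^2(\mu)$ be a closed subspace. Functions on $\Gamma$ act by multiplication. For $v\in C(\Gamma,\mathbb R)$, let $P=P(v)$ be the orthogonal projection onto $H$ in $L^2(e^v\mu)$, and let $Q=1-P$. Then
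$$P(v)=\big(P(0)e^v|_H\big)^{-1}P(0)e^v,$$
so $P$ is smooth in $v$.

Let $D_w$ be the derivative in $v$ in the direction $w$, extended complex-linearly to complex $w$. These derivatives commute with each other, and the formula above gives
$$D_wP=Pw-PwP=PwQ.\tag{2}$$

Fix $u_1,\dots,u_n\in C(\Gamma,\mathbb C)$ such that each Hankel operator $h_i=Qu_iP$ has rank at most one. We have $h_i(v)=Q(v)h_i(0)P(v)$. Hence the rank condition does not depend on $v$, and $h_i$ is smooth in trace norm. Using the inner product of $L^2(e^v\mu)$, write
$$h_if=\langle f,k_i\rangle\ell_i,\qquad S_{ij}=\langle k_j,k_i\rangle,\qquad L_{ij}=\langle\ell_i,\ell_j\rangle,$$
with $k_i\in H$, and define
$$\Pi^+=\operatorname{per}S\,\det L,\qquad \Pi^-=\det S\,\operatorname{per}L.$$

Let $\eta_i,\bar\eta_i$ $(1\le i\le n)$ be anticommuting generators of an exterior algebra. They commute with operators. Write $[\,\cdot\,]_{\rm top}$ for the coefficient of $\prod_i\bar\eta_i\eta_i$. For any matrix $C$,
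$$\Big[\exp\sum_{i,j}\bar\eta_j\eta_iC_{ij}\Big]_{\rm top}=\det C.\tag{3}$$

Put $d=\sum_j\bar\eta_jD_{\bar u_j}$. This is an odd derivation with $d^2=0$. Define operators on the fixed space $H$ by
$$A=\sum_i\eta_i\,Pu_i|_H,\qquad R=dA=\sum_{i,j}\bar\eta_j\eta_i\,P\bar u_jQu_i|_H,$$
where the last equality is (2). The coefficients of $R$ have finite rank, so we can set $\tau_m=\operatorname{tr}R^m$.

**Lemma 1.** $\displaystyle\Pi^\pm=\Big[\exp\sum_{m\ge1}\frac{(\pm1)^{m-1}}m\,\tau_m\Big]_{\rm top}$.

*Proof.* Put $\mathcal N_{ji}=\bar\eta_j\eta_iL_{ij}$. These entries commute and are nilpotent. Since $P\bar u_jQu_iP=h_j^*h_i$, we have $Rf=\sum\mathcal N_{ji}\langle f,k_i\rangle k_j$. Thus $\tau_m=\operatorname{tr}(\mathcal NS)^m$, and the two exponentials are $\det(1-\mathcal NS)^{-1}$ and $\det(1+\mathcal NS)$.

Let $x$ be a complex Gaussian vector with $\mathbb Ex_i\bar x_j=S_{ij}$. As a power series in the entries of $\mathcal N$,
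$$\det(1-\mathcal NS)^{-1}=\mathbb E\exp\sum\bar x_j\mathcal N_{ji}x_i.$$
By (3), its top coefficient is $\det L\cdot\mathbb E\prod|x_i|^2=\det L\,\operatorname{per}S$.

The top-degree part of $\det(1+\mathcal NS)$ is $\det\mathcal N\det S$. In $\det\mathcal N$, the sign of each permutation cancels the sign from reordering the $\eta_i$. So $[\det\mathcal N]_{\rm top}=\operatorname{per}L$. ∎

**Lemma 2.** *We have $d\tau_1=0$ and*
$$\Pi^\pm=\big[e^{\tau_1}+d\Theta^\pm\big]_{\rm top},$$
*where $\Theta^\pm$ is a universal polynomial in the $\tau_m$ $(m\ge1)$ and the $\operatorname{tr}(AR^{m-1})$ $(m\ge2)$.*

*Proof.* Since $dR=d^2A=0$, we have $d\tau_m=0$ for all $m$. For $m\ge2$ the operator $AR^{m-1}$ is smooth in trace norm, and $\tau_m=d\operatorname{tr}(AR^{m-1})$. So the exponent in Lemma 1 has the form $\tau_1+d\beta$ with $\beta$ odd. For even $\tau$ with $d\tau=0$ and odd $\beta$,
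$$e^{\tau+d\beta}=e^\tau+d\Big(e^\tau\beta\sum_{k\ge1}\frac{(d\beta)^{k-1}}{k!}\Big).\tag{4}$$
This proves the lemma. ∎

We will also use the following observation.

**Gauge invariance.** Suppose $\phi$ and $1/\phi$ are bounded measurable functions. Multiplication by $\phi$ is a unitary map $L^2(|\phi|^2\mu)\to L^2(\mu)$ that commutes with all multiplication operators. Hence the trace of any trace-class product of $P$'s, $Q$'s and multiplication operators is the same for the pair $(H,|\phi|^2\mu)$ as for $(\phi H,\mu)$.

## 3. Theorem A for bordered surfaces

In this section $X$ is a relatively compact domain, with smooth analytic boundary $\Gamma$, in a noncompact Riemann surface. Let $\omega$ be harmonic measure at $o$, and let $H$ be the Hardy space with trivial character. We use three classical facts.

- **(H1)** The norm of $H^2_\chi$ is the $L^2(\omega)$ norm of the boundary modulus. Boundary values identify $H$ with a closed subspace of $L^2(\omega)$ [H].
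- **(H2)** Let $\nu$ be a zero-free holomorphic $1$-form near $\overline X$. The annihilator of $H$ in $L^2(\omega)$ under the pairing $\frac1{2\pi i}\int_\Gamma f_1f_2\,\nu$ is $H$. This is Cauchy's theorem together with the F. and M. Riesz theorem for bordered surfaces [Re, Ro].
- **(H3)** Let $G$ be the Green function, and let $c(z)=\lim_{x\to z}e^{-G(x,z)}/|x-z|$ in a local coordinate. Then $\partial\bar\partial\log c(z)=\pi K_X(z,z)$ [Su].

We apply Section 2 to $(H,\omega)$. Let $S_v(z,w)$ and $F_v$ be the reproducing kernel and the Gaussian function of $H$ with the norm $\|\cdot\|_v$ of $L^2(e^v\omega)$.

### Step 1. Weights and characters

Let $\tilde v$ be the harmonic extension of $v$, and $\tilde v^*$ its multivalued conjugate. Put $\phi_v=\exp\frac12(\tilde v+i\tilde v^*)$. Fix a basis $C_1,\dots,C_g$ of $H_1(X,\mathbb Z)$, and define
$$J(v)=\Big(\frac1{4\pi}\int_{C_a}d\tilde v^*\Big)_{a=1}^g\in\mathbb R^g.$$
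Identify the character group with $T=\mathbb R^g/\mathbb Z^g$. The character of $\phi_v$ is $\chi=J(v)\bmod\mathbb Z^g$. By (H1), $f\mapsto\phi_vf$ is unitary from $(H,\|\cdot\|_v)$ onto $H^2_\chi$. So the zeros of $F_v$ and of $F_\chi$ have the same law.

The linear map $J$ is onto. Indeed, by the Behnke–Stein theorem a slightly larger surface carries a holomorphic $1$-form with any prescribed purely imaginary periods, and we can take $v$ to be the real part of its primitive. Choose $w_1,\dots,w_g$ that $J$ maps to the standard basis.

If $J(v)\in\mathbb Z^g$, then $\phi_v$ is single-valued and $\phi_vH=H$. By gauge invariance, all the traces in Section 2 are therefore smooth functions on $T$. On such functions $D_w$ acts as the constant vector field $J(w)\cdot\nabla$. Writing $\operatorname{Av}$ for the Haar average over $T$, we get
$$\operatorname{Av}D_w\Phi=0,\qquad \operatorname{Av}d\Theta=0.\tag{5}$$

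### Step 2. The correlation functions of $F_v$

For $z\in X$, choose $b_z$ holomorphic near $\overline X$, with $z$ as its only zero in $\overline X$ and $b_z'(z)=1$ in a local coordinate. Put $u_z=1/b_z$.

Two choices of $u_z$ differ by an element of $H$, so they give the same operator $Qu_zP$. Near any $z_0$ we may take $b_z=(b_{z_0}-b_{z_0}(z))/b_{z_0}'(z)$. Hence $Qu_zP$ depends holomorphically on $z$. It transforms as a $1$-form in $z$.

Fix distinct $z_1,\dots,z_n$, and put $u_i=u_{z_i}$. For $f\in H$ we have $(f-f(z_i))u_i\in H$, so $h_if=f(z_i)\,Qu_i$. Thus $h_i$ has rank one, with
$$\ell_i=Qu_i,\qquad k_i=S_v(\cdot,z_i),\qquad S_{ij}=S_v(z_i,z_j).$$

**Lemma 3.** *Put $b=\prod_ib_{z_i}$ and $v'=v+\log|b|^2$. The $n$-point function $\rho_n^v$ of the zeros of $F_v$ satisfies*
$$\pi^n\rho^v_n(z_1,\dots,z_n)=\Pi^+(v').$$

*Proof.* We factor out the prescribed zeros, as in [PV] and [KS]. Multiplication by $b$ is unitary from $(H,\|\cdot\|_{v'})$ onto the subspace $bH$ of $(H,\|\cdot\|_v)$. This subspace consists of the functions vanishing at all the $z_i$. So $F_v$, conditioned to vanish there, has the law of $bF_{v'}$. The numerator in (1) is therefore $\prod_i|b'(z_i)|^2\operatorname{per}S(v')$.

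Consider
$$f_i=b\,\ell_i(v')=bu_i-b\,P(v')u_i\in H.$$
In $L^2(e^v\omega)$ these functions are orthogonal to $bH$ and have Gram matrix $L(v')$. They satisfy $f_i(z_j)=\delta_{ij}b'(z_i)$. Hence $(f_i/b'(z_i))$ and $(k_i(v))$ are dual bases of $H\ominus bH$. Dual bases have reciprocal Gram determinants, so
$$\det S(v)\,\det L(v')=\prod_i|b'(z_i)|^2.\tag{6}$$
Substituting in (1) proves the lemma. ∎

The map $v\mapsto v'$ is a translation of $T$. By Lemmas 2 and 3 and by (5), the correlation functions for Haar-random $\chi$ satisfy
$$\pi^n\rho_n=\operatorname{Av}\Pi^+=\big[\operatorname{Av}e^{\tau_1}\big]_{\rm top}.\tag{7}$$

### Step 3. The average passes into the exponent

Put $t_i(w)=\operatorname{tr}(PwQu_i|_H)$, a smooth function on $T$. Since $PwQu_i|_H=D_w(Pu_i|_H)$, we have $D_{w'}t_i(w)=D_wt_i(w')$. With $\Delta=\sum_aD_{w_a}^2$, the Laplacian of $T$, it follows that
$$\Delta t_i(w)=D_w\sum_aD_{w_a}t_i(w_a).$$
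The last sum has mean zero, so it equals $\Delta\Psi_i$ for a smooth function $\Psi_i$ that does not depend on $w$. Then $t_i(w)-D_w\Psi_i$ is harmonic on $T$, hence equal to the constant $\operatorname{Av}t_i(w)$. Since $\tau_1=\sum\bar\eta_j\eta_i\,t_i(\bar u_j)$, we obtain
$$\tau_1=\operatorname{Av}\tau_1+d\sum_i\eta_i\Psi_i.$$
By (4) and (5), $\operatorname{Av}e^{\tau_1}=e^{\operatorname{Av}\tau_1}$. Now (3) and (7) give
$$\pi^n\rho_n(z_1,\dots,z_n)=\det[\kappa(z_i,z_j)],\qquad\kappa(z,w)=\operatorname{Av}\operatorname{tr}(P\bar u_wQu_zP).\tag{8}$$
So the zeros are determinantal.

### Step 4. The kernel is the Bergman kernel

The kernel $\kappa$ is holomorphic in $z$ and antiholomorphic in $w$. It therefore suffices to prove that $\kappa(z,z)=\pi K_X(z,z)$.

Put $s_v(z)=e^{\tilde v(z)}S_v(z,z)$. This is the diagonal of the reproducing kernel of $H^2_\chi$, so it depends on $v$ only through its image in $T$. By (1), and by (8) with $n=1$,
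$$\kappa(z,z)=\partial\bar\partial\operatorname{Av}\log s_v(z).$$

Take $\nu$ as in (H2), and write $|\nu|/2\pi=e^y\omega$ on $\Gamma$, with $y$ continuous. Under the pairing in (H2), the norm dual to $\|\cdot\|_v$ is $\|\cdot\|_{2y-v}$. By (H2) and the residue theorem,
$$\|Q(v)u_z\|_v^2=\sup_{0\ne f\in H}\frac{|f(z)\nu(z)|^2}{\|f\|^2_{2y-v}}=|\nu(z)|^2S_{2y-v}(z,z).$$
Here $\nu(z)$ is the coefficient of $\nu$ in the local coordinate. Combining this with (6) for $n=1$, where $v'=v+\log|b_z|^2$, gives
$$S_v(z,z)\,S_{2y-v'}(z,z)\,|\nu(z)|^2=1.$$

The harmonic extension of $\log|b_z|$ from $\Gamma$ is $\log|b_z|+G(\cdot,z)$. Its value at $z$ is $-\log c(z)$. Therefore
$$s_v(z)\,s_{2y-v'}(z)=c(z)^2e^{2\tilde y(z)}|\nu(z)|^{-2}.$$
For fixed $z$, the map $v\mapsto2y-v'$ preserves Haar measure on $T$. Taking logarithms and averaging,
$$\operatorname{Av}\log s_v(z)=\log c(z)+\tilde y(z)-\log|\nu(z)|.$$
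The last two terms are harmonic, so (H3) gives $\kappa(z,z)=\pi K_X(z,z)$. This proves Theorem A for bordered surfaces.

*Proof of the Corollary.* Write $\varrho\,|dz|=e^{v_0}\omega$, and let $C_j$ encircle the $j$-th hole. Then
$$J\Big(v_0+\sum_jU_j\log|z-a_j|^2\Big)=J(v_0)+(U_1,\dots,U_g),$$
which is uniform on $T$. For the annulus, take $a_1=0$ and let $\varrho\,|dz|$ be normalized arc length on each circle. The monomials are then an orthogonal basis with $\|z^n\|^2=1+q^{2(n+U)}$. ∎

*Remark.* For $n=1$, formulas (6) and (7) now give the identity
$$\pi K_X(z,z)=c(z)^2\operatorname{Av}\frac{s_{v'}(z)}{s_v(z)}.$$
The logarithm of the ratio has mean zero, so Jensen's inequality yields $\pi K_X\ge c^2$. This is a short proof of the inequality conjectured by Suita [Su] and proved by Błocki [B] and Guan–Zhou [GZ].

## 4. Theorem A in general

Exhaust $X$ by relatively compact domains $X_N\ni o$ with analytic boundary, such that $X\setminus X_N$ has no compact component. Then $H_1(X_N,\mathbb Z)\to H_1(X,\mathbb Z)$ is injective. Restriction of characters is therefore a continuous surjective homomorphism, and it carries Haar measure to Haar measure.

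Fix $\chi$ with $H^2_\chi(X)\neq\{0\}$, and regard $\chi$-automorphic functions as sections of the corresponding flat unitary line bundle. Let $S_N$ and $S$ be the reproducing kernels of $H^2_\chi(X_N)$ and $H^2_\chi(X)$.

By Harnack's theorem, the norms on $X_N$ increase to the norm on $X$. Restriction is thus contractive, so $S_N-S$ is a positive semidefinite kernel on $X_N$, and $S_N(z,z)$ decreases in $N$. Take unit vectors $f_N\in H^2_\chi(X_N)$ with $|f_N(z)|^2=S_N(z,z)$. A subsequence converges locally uniformly to an element of the unit ball of $H^2_\chi(X)$. Hence $S_N(z,z)\downarrow S(z,z)$, and the convergence is locally uniform by Dini's theorem.

The Gaussian function of $H_\chi^2(X_N)$ has the law of $F_\chi+E_N$, where $E_N$ is an independent Gaussian section with covariance $S_N-S$. By the sub-mean-value inequality, $E_N\to0$ locally uniformly in probability. Since $F_\chi\not\equiv0$ almost surely, Hurwitz's theorem shows that the zero processes converge in law to that of $F_\chi$.

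Now integrate over $\chi$. By Section 3 and bounded convergence, the Bergman processes of $X_N$ converge in law to the zero process in Theorem A.

On the other hand, the same argument with reproducing kernels gives $K_{X_N}\to K_X$ locally uniformly. Expand the Laplace functionals in correlation functions and dominate by Hadamard's inequality. This shows that the Bergman processes of $X_N$ converge to that of $X$. The two limits coincide, which proves Theorem A. ∎

## 5. Proof of Theorem B

Let $m$ be normalized arc length on $\mathbb T$. Let $\mu$ be the image of the Stieltjes measure of $t\mapsto\gamma_{\theta t}$ on $[0,1]$ under $t\mapsto\zeta=e^{2\pi it}$. This is the gamma random measure:
$$\mathbb E\exp\Big(-\int f\,d\mu\Big)=\exp\Big(-\theta\int\log(1+f)\,dm\Big),\qquad f\ge0.\tag{9}$$
It has infinite support almost surely. Given $\mu$, the function $F_\theta$ is Gaussian with covariance
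$$S_\mu(z,w)=\langle u_z,u_w\rangle_{L^2(\mu)},\qquad u_z(\zeta)=\frac1{\zeta-z}.$$

We use the following known results. The first two are in [Si, Chapters 1, 3 and 4].

- **(G1)** Define the Schur function $f_0$ of $\mu$ by $\int\frac{\zeta+z}{\zeta-z}\,d\mu=\mu(\mathbb T)\frac{1+zf_0}{1-zf_0}$. Put $\alpha_k=f_k(0)$ and $zf_{k+1}=(f_k-\alpha_k)/(1-\bar\alpha_kf_k)$. The $\alpha_k$ are the Verblunsky coefficients of $\mu$, and $f_k$ is a fixed function of $(\alpha_k,\alpha_{k+1},\dots)$.
- **(G2)** Orthonormalizing $1,\zeta,\zeta^{-1},\zeta^2,\dots$ gives a basis $e_0,e_1,\dots$ of $L^2(\mu)$. In this basis, multiplication by $\zeta$ is the five-diagonal CMV matrix. Apart from the first rows, its entries are functions of the neighbouring $\alpha_k$, given by a rule of period two.
- **(G3)** Let $(\zeta_j)_{j=1}^N$ have density proportional to $\prod_{i<j}|\zeta_i-\zeta_j|^\beta$, and give these points independent Dirichlet$(\beta/2,\dots,\beta/2)$ weights. The coefficients $\alpha_0,\dots,\alpha_{N-2}$ of the resulting measure are independent, and $\alpha_k$ has density proportional to $(1-|\alpha|^2)^{\beta(N-k-1)/2-1}$ on $\mathbb D$ [KN, Proposition 4.2].
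- **(G4)** For bounded real $v$, the law of $e^v\mu$ is absolutely continuous with respect to the law of $\mu$ [TVY].

The next lemma is the circular analogue of a result for Jacobi matrices in [NTT].

**Lemma 4.** *The Verblunsky coefficients of the gamma measure $\mu$ are independent and identically distributed.*

*Proof.* In (G3) take $\beta=2\theta/N$. Let $\mu_N=\sum g_j\delta_{\zeta_j}$, with independent Gamma$(\theta/N)$ weights $g_j$. Its normalization is the measure in (G3).

The density of $(\zeta_j)$ with respect to $m^{\otimes N}$ is at most $N^\theta$. Indeed, $\prod_{i<j}|\zeta_i-\zeta_j|^2\le N^N$ by Hadamard's inequality, and the normalizing constant is at least $1$ by Jensen's inequality. Hoeffding's inequality then shows that the empirical measure of the $\zeta_j$ tends to $m$ in probability.

For continuous $f\ge0$, the Laplace functional of $\mu_N$ is $\mathbb E\exp\big(-\frac\theta N\sum_j\log(1+f(\zeta_j))\big)$, which tends to (9). So $\mu_N\to\mu$ in law. Each $\alpha_k$ is continuous at measures of infinite support. By (G3), the $\alpha_k(\mu)$ are independent with common density proportional to $(1-|\alpha|^2)^{\theta-1}$. ∎

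### Step 1. A formula for the correlation functions

Let $V_M$ be the space of polynomials of degree less than $M$. Let $P_M$ be the projection onto $V_M$ in $L^2(\mu)$, and let $Q_M=1-P_M$. Given $\mu$, let $F^M$ be the Gaussian analytic function with covariance
$$S^M(z,w)=\langle Q_Mu_z,Q_Mu_w\rangle.$$

**Lemma 5.** *After averaging over $\mu$, the zeros of $F^M$ have the same law as those of $F_\theta$.*

*Proof.* Write $\simeq$ for equality of kernels up to a factor $h(z)\overline{h(w)}$ with $h$ holomorphic and zero-free. Put
$$\mathcal S_f(z,w)=\frac{1-f(z)\overline{f(w)}}{1-z\bar w}.$$
The identity
$$\frac{\zeta+z}{\zeta-z}+\overline{\Big(\frac{\zeta+w}{\zeta-w}\Big)}=2(1-z\bar w)\,u_z\bar u_w$$
gives $S_\mu\simeq\mathcal S_{zf_0}$.

Let $\mathcal C$ be the operation on covariances that conditions the function to vanish at $0$ and then divides it by $z$. It respects $\simeq$. Since $\mathcal S_{zf}=1+z\bar w\,\mathcal S_f$, we have $\mathcal C\mathcal S_{zf_k}=\mathcal S_{f_k}$. Also $\mathcal S_{f_k}\simeq\mathcal S_{zf_{k+1}}$, because $zf_{k+1}$ is a disc automorphism applied to $f_k$. Hence $\mathcal C^MS_\mu\simeq\mathcal S_{zf_M}$.

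On the other hand,
$$u_z=\sum_{k<M}z^k\zeta^{-k-1}+z^M\zeta^{-M}u_z.$$
Conditioning the first $M$ Taylor coefficients to vanish projects $u_z$ off $\zeta^{-M}V_M$. Multiplying by the unitary $\zeta^M$ shows that $\mathcal C^MS_\mu=S^M$.

So $S^M\simeq\mathcal S_{zf_M}$. By Lemma 4, $f_M$ has the same law as $f_0$. ∎

Fix distinct $z_1,\dots,z_n\in\mathbb D$, and put $u_i=u_{z_i}$ and $b=\prod(\zeta-z_i)$. Apply Section 2 to
$$V=V_M+\operatorname{span}(u_1,\dots,u_n)=b^{-1}V_{M+n},$$
with complementary projection $Q_V$. For $f\in V$, partial fractions give $Q_Vu_if=(\operatorname{Res}_{z_i}f)\,Q_Vu_i^2$. So the Hankel operators have rank one, with $\ell_i=Q_Vu_i^2$.

Since $\partial_zu_z=u_z^2$, the matrix $L$ is the conditional covariance in (1) for $F^M$. The vectors $k_i$ represent the residue functionals, so they form the basis of $V\ominus V_M$ dual to $(Q_Mu_i)$. Hence $\det S=1/\det[S^M(z_i,z_j)]$.

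By (1), $\pi^n$ times the $n$-point function of $F^M$ given $\mu$ equals $\Pi^-$ for the pair $(V,\mu)$. Write $\Pi^-_M(\mu)$ for $\Pi^-$ of the pair $(V_M,\mu)$. Gauge invariance and Lemma 5 show that the correlation functions of $F_\theta$ satisfy, almost everywhere,
$$\pi^n\rho_n(z_1,\dots,z_n)=\mathbb E\,\Pi^-_M\big(|b|^{-2}\mu\big)\qquad\text{for every }M\ge n.\tag{10}$$

### Step 2. An invariant average

From now on $M$ is even. We consider sequences $\Phi=(\Phi_M)$ of functions of a measure $\mu$ of infinite support. Let $\mathcal A$ be the algebra generated by the constants, by the following sequences, and by their shifts $\Phi^{(l)}=(\Phi_{M+2l})$:

1. traces of products of $P_M$, $Q_M$ and smooth multiplication operators that contain a factor $Q_MwP_M$ or $P_MwQ_M$;
2. differences $\operatorname{tr}(P_{M+2}w)-\operatorname{tr}(P_Mw)$ with $w$ smooth.

By (2), $\mathcal A$ is stable under $D_w$ for smooth $w$. It contains $\Pi^-$ and the coefficients of $\tau_1$ and $\Theta^-$ for the pairs $(V_M,\mu)$.

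**Lemma 6.** *Each $\Phi\in\mathcal A$ is bounded uniformly in $M$ and $\mu$. For each $\varepsilon>0$ there are $r$ and a bounded measurable function $\varphi$ such that*
$$|\Phi_M(\mu)-\varphi(\alpha_{M-r},\dots,\alpha_{M+r})|\le\varepsilon$$
*for all $\mu$ and all even $M>r$.*

*Proof.* It suffices to treat the generators. We have $\zeta^{1-M/2}V_M=\operatorname{span}(e_0,\dots,e_{M-1})$. By gauge invariance, in each trace we may replace $P_M$ by the projection onto this span. A generator of the second kind then equals $\langle we_M,e_M\rangle+\langle we_{M+1},e_{M+1}\rangle$.

Suppose first that all multipliers are trigonometric polynomials. By (G2) they are band matrices. The nonzero entries of $Q_MwP_M$ and $P_MwQ_M$ lie within bounded distance of position $(M,M)$. So for large $M$ each generator is exactly a fixed function of finitely many $\alpha_k$ near $\alpha_M$.

In general, $Q_M\zeta^kP_M$ has norm at most $1$ and rank at most $|k|$. So the trace norms of $Q_MwP_M$ and $P_MwQ_M$ are at most $\sum_k|k||\hat w(k)|$. This gives the uniform bound. It also shows that truncating the Fourier series of the multipliers approximates the generators uniformly in $M$ and $\mu$. ∎

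By Lemmas 4 and 6, the limit
$$\operatorname{Av}\Phi=\lim_{M\to\infty}\mathbb E\,\Phi_M(\mu)$$
exists for the gamma measure. By independence of distant blocks of coefficients,
$$\lim_{l\to\infty}\operatorname{Av}\big(\Phi_1^{(l)}\Phi_2^{(2l)}\cdots\Phi_n^{(nl)}\big)=\prod_j\operatorname{Av}\Phi_j\tag{11}$$
for any $n$ elements $\Phi_1,\dots,\Phi_n$ of $\mathcal A$.

Likewise $\mathbb E[Z\,\Phi_M(\mu)]\to\mathbb EZ\cdot\operatorname{Av}\Phi$ for every integrable $Z$. To see this, replace $\Phi_M$ by $\varphi$, and approximate $\mathbb E[Z\mid\alpha_0,\alpha_1,\dots]$ in $L^1$ by a function of finitely many coefficients. Taking for $Z$ the density given by (G4), we get
$$\lim_{M\to\infty}\mathbb E\,\Phi_M(e^v\mu)=\operatorname{Av}\Phi\qquad\text{for all smooth real }v.\tag{12}$$

Now take expectations in
$$\Phi_M(e^v\mu)-\Phi_M(\mu)=\int_0^1(D_v\Phi)_M(e^{tv}\mu)\,dt$$
and let $M\to\infty$. By (12) and bounded convergence, $\operatorname{Av}D_v\Phi=0$. Thus (5) holds for this average too.

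### Step 3. The zeros are determinantal

By (10), (12), Lemma 2 and (5),
$$\pi^n\rho_n=\operatorname{Av}\Pi^-=\frac1{n!}\big[\operatorname{Av}(\tau_1^n)\big]_{\rm top}.$$
By (2),
$$\tau_1^{(l)}-\tau_1=d\sum_i\eta_i\big(\operatorname{tr}(P_{M+2l}u_i)-\operatorname{tr}(P_Mu_i)\big),$$
and the coefficients in this sum lie in $\mathcal A$. Also $d\tau_1^{(l)}=0$ for every $l$. So replacing the factors of $\tau_1^n$ by shifts, one at a time, changes the product only by terms of the form $d\Theta$ with coefficients in $\mathcal A$. Hence
$$\operatorname{Av}(\tau_1^n)=\operatorname{Av}\big(\tau_1^{(l)}\tau_1^{(2l)}\cdots\tau_1^{(nl)}\big)\qquad\text{for every }l.$$
By (11) this equals $(\operatorname{Av}\tau_1)^n$. From (3) we conclude that
$$\pi^n\rho_n=\det[\kappa(z_i,z_j)],\qquad\kappa(z,w)=\lim_{M\to\infty}\mathbb E\operatorname{tr}(P_M\bar u_wQ_Mu_zP_M).$$
Since $Q_Mu_zP_M$ has rank one, these traces are bounded by $\|u_z\|_\infty\|u_w\|_\infty$. So $\kappa$ is holomorphic in $z$ and antiholomorphic in $w$, and it is determined by its diagonal.

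### Step 4. The kernel

Put $s=|z|^2$ and $p_z(\zeta)=(1-s)/|\zeta-z|^2$. By (1),
$$\kappa(z,z)=\partial\bar\partial\big(I(s)-\log(1-s)\big),\qquad I(s)=\mathbb E\log\frac{\int p_z\,d\mu}{\mu(\mathbb T)}.$$
Differentiation commutes with the expectation because the logarithm and its derivatives in $z$ are locally bounded, uniformly in $\mu$.

For $t>0$, define $\lambda=\lambda(t)>1$ by
$$t=\frac{(\lambda-1)(1-s/\lambda)}{1-s}.$$
Then $|\zeta-z|^2+t(1-s)=\lambda|\zeta-z/\lambda|^2$ on $\mathbb T$, so $\int\log(1+tp_z)\,dm=\log\lambda$. Frullani's integral and (9) give
$$I(s)=\int_0^\infty\big((1+t)^{-\theta}-\lambda(t)^{-\theta}\big)\frac{dt}t.$$
We have
$$\frac{dt}t=\frac{d\lambda}{\lambda-1}+\sum_{k\ge1}s^k\lambda^{-k-1}\,d\lambda,$$
and $(\lambda-1)/t\to1$ as $t\to0$. Cut the integral off at $t=\varepsilon$ and let $\varepsilon\to0$. The contribution of $\lambda^{-\theta}\,d\lambda/(\lambda-1)$ cancels that of $(1+t)^{-\theta}\,dt/t$, leaving
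$$I(s)=-\sum_{k\ge1}\frac{s^k}{\theta+k}.$$
Since $\partial\bar\partial s^k=k^2s^{k-1}$,
$$\kappa(z,z)=\sum_{k\ge1}k^2\Big(\frac1k-\frac1{\theta+k}\Big)s^{k-1}=\pi K_\theta(z,z).$$
Hence $\kappa=\pi K_\theta$, which proves Theorem B. ∎
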